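\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\rk}{\operatorname{rank}}
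\newcommand{\tw}{\tilde{\omega}}

\begin{document}

\title{Hard Lefschetz for monotone circle actions and K-cosymplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact monotone symplectic manifold with a Hamiltonian circle action with isolated fixed points satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. In particular, its even Betti numbers are unimodal. This answers questions of Karshon and Tolman for symplectic Fano manifolds of every dimension. The same conclusions hold for all regular reduced spaces, and more generally whenever the symplectic class is rational and the first Chern class is positive on invariant holomorphic spheres. We realize the cohomology of the reduced spaces as nearby cycles of one holonomic $\cD$-module on $(\bC^*)^2$, and apply Mochizuki's theory to its composition factors. As a consequence, the Lefschetz map of a compact monotone K-cosymplectic manifold with $b_1=1$ and finitely many closed Reeb orbits is an isomorphism.
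\end{abstract}

\noindent{\bfseries\sffamily MSC Classification [2020]:} Primary 53D20, 53D45; secondary 53D15, 14F10, 55N91.

\section{Introduction}

In \cite{CdLM}, Chinea, de Le\'on and Marrero proved a Lefschetz theorem for compact coK\"ahler manifolds. Bazzoni and Goertsches \cite{BG} observed that the Lefschetz map is still defined on a compact K-cosymplectic manifold, where it can fail to be bijective. They also showed that when $b_1=1$ and the closed Reeb orbits are finite in number, these orbits count the basic cohomology. One would like to know whether such manifolds have the Lefschetz property.

A leaf of such a manifold carries a Hamiltonian circle action with isolated fixed points, so this is a form of a well-known problem. Karshon asked whether every compact symplectic manifold with such an action satisfies the hard Lefschetz theorem. Tolman asked whether at least its even Betti numbers are unimodal (see \cite[Problems 4.2 and 4.3]{BIRS}). Classical Hodge theory is not available, since there need not be an invariant K\"ahler structure \cite{Tolman}.

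The Lefschetz property is known for semifree actions \cite{TW1}, for momentum maps which are constant on the fixed points of each index \cite{CK2}, and for index-increasing GKM actions in dimension six \cite{CK3}. Unimodality was proved by Cho and Kim in dimension eight \cite{CK1}, and by Cho for index-increasing momentum maps \cite{Cho1} and, very recently, in dimension ten \cite{Cho2}; see also \cite{Luo}. These proofs combine the localization formula with sign arguments.

Both questions are of particular interest for \emph{monotone}, or symplectic Fano, manifolds, for which $c_1$ is a positive multiple of $[\omega]$. Fine and Panov showed that these need not be K\"ahler \cite{FP}, and much recent work asks how close they come to Fano varieties in the presence of a torus action. Unimodality appears there as a hypothesis, for instance in \cite{KSZ}.

In this paper we answer both questions for monotone manifolds. \emph{A compact monotone symplectic manifold with a Hamiltonian circle action with isolated fixed points satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, and so do all its regular reduced spaces} (Theorem \ref{thm:main}). There is no condition on the dimension, the weights or the order of the indices. It is enough that $[\omega]$ be rational and that $c_1$ be positive on invariant holomorphic spheres. We do not settle the questions without this positivity; see Remark \ref{rem:limit}.

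The idea is as follows. The quantum connection and the shift operator turn equivariant quantum cohomology into a $\cD$-module in two variables, and positivity makes this module algebraic. Each rational level $t$ of the momentum map defines a divisor at infinity of $(\bC^*)^2$. Along this divisor we find the cohomology of the reduced space at $t$, and the logarithm of the monodromy is multiplication by the reduced symplectic class. By the work of Mochizuki, the monodromy of each composition factor behaves like that of a polarized variation of Hodge structure. This allows us to follow its Jordan blocks from the minimum of the momentum map to the maximum.

Several ingredients are due to others. Shift operators go back to Seidel \cite{Seidel}, to Okounkov and Pandharipande, and to Braverman, Maulik and Okounkov \cite{BMO}. We use them in the form given by Iritani \cite{Ir1}; see \cite{GMP} for monotone symplectic manifolds. That they relate a manifold to its quotients is an idea of Teleman \cite{Teleman}, developed by Iritani \cite{Ir2}, and our map $k_I$ in Section \ref{sec:reduced} is a coefficient of Iritani's discrete Fourier transform. Our way of following signatures across critical levels is modelled on McMullen \cite{McM}. We use without proof the foundations of equivariant Gromov--Witten theory \cite{HS,Hirschi} and Theorem \ref{thm:mochizuki}, which is due to Mochizuki.

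Section \ref{sec:actions} collects facts on circle actions, and Section \ref{sec:quantum} constructs the $\cD$-module. Section \ref{sec:nearby} treats nearby cycles on a two-dimensional torus, which we compute for our module in Section \ref{sec:reduced}. The main theorem is proved in Section \ref{sec:lefschetz}. Section \ref{sec:reeb} contains the application to K-cosymplectic manifolds and an example.

\section{Circle actions with isolated fixed points}\label{sec:actions}

Let $(M,\omega)$ be a compact connected symplectic manifold of dimension $2n\geq 2$, with an effective Hamiltonian circle action. We assume that the fixed point set $F$ is finite, and write $\mu$ for the momentum map. For $p\in F$, let $w_{p,1},\ldots,w_{p,n}$ be the weights, with the convention that they are positive at the minimum of $\mu$. We set
\[
\mu_p=\mu(p),\qquad e_p=\prod_l w_{p,l},\qquad i_p=\#\{l\mid w_{p,l}<0\},\qquad \nu_p=n-2i_p,\qquad d=n-1.
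\]

\subsection{Positive actions}

\begin{definition}
The action is \textbf{positive} if there is an invariant $\omega$-tame almost complex structure $J$ such that $c_1(M)$ is positive on every non-constant $J$-holomorphic sphere with invariant image.
\end{definition}

The circle rotates a simple invariant sphere with some speed $m\geq 1$. If $p$ is the lower and $p'$ the upper pole, and $\beta$ is the class of the sphere, then
\begin{equation}\label{eq:sphere}
\omega(\beta)=\frac{\mu_{p'}-\mu_p}{m},\qquad c_1(\beta)=\frac{1}{m}\sum_l (w_{p,l}-w_{p',l}).
\end{equation}

\begin{example}
If $M$ is monotone, the action is positive. By \eqref{eq:sphere}, it is also positive if the sum of the weights at $p$ exceeds that at $p'$ whenever $\mu_p<\mu_{p'}$.
\end{example}

For a positive action, \eqref{eq:sphere} and $c_1\geq 1$ give
\begin{equation}\label{eq:bound}
\omega(\beta)\leq (\max\mu-\min\mu)\,c_1(\beta)
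\end{equation}
for every sum $\beta$ of classes of invariant $J$-holomorphic spheres.

\subsection{Cohomology of the reduced spaces}

Unless stated otherwise, coefficients are complex. Let $A=\bigoplus_kA^k$, where $A^k=H^{2k}_{S^1}(M)$, and let $x$ be the generator of $H^2_{S^1}(\mathrm{pt})$. We write $a_p\in\bC[x]$ for the restriction of $a\in A$ to $p\in F$. The class $[\omega]$ has an extension $\tw\in A^1$ with $\tw_p=-\mu_px$.

A \textbf{chamber} is a component $I$ of $\bR\setminus\mu(F)$. For $t\in I$, the reduced space $(M_t,\omega_t)$ is a symplectic orbifold of dimension $2d$, empty if $I$ is unbounded. For $m\in\bZ$ we put $[m]=(\zeta^m-\zeta^{-m})/(\zeta-\zeta^{-1})$ and $m_+=\max(m,0)$. The following facts are standard; see \cite{Kirwan,Kalkman,TW2}.

\begin{proposition}\label{prop:classical}
The odd cohomology of $M$ and of the $M_t$ vanishes. Moreover:
\begin{enumerate}
\item $A$ is a free $\bC[x]$-module which injects into $\bigoplus_{p\in F}\bC[x]$, and $(a,b)=\sum_p a_pb_p/(e_px^n)$ is a perfect $\bC[x]$-valued pairing on $A$.
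\item If $a\in A$ vanishes at all fixed points with $\mu<\mu_p$, then $x^{i_p}$ divides $a_p$. There is a real class $\tau_p^+\in A^{i_p}$ which restricts to $x^{i_p}$ at $p$ and to zero at all other fixed points with $\mu\leq\mu_p$. The same holds with the inequalities reversed and $n-i_p$ in place of $i_p$; we call the resulting class $\tau_p^-$.
\item For $t\in I$, the Kirwan map $\kappa_I\colon A\to H_I:=H^*(M_t)$ is onto. Its kernel is spanned by the classes which vanish at all fixed points below $I$, together with those which vanish at all fixed points above $I$. We have $\kappa_I(\tw+tx)=[\omega_t]$ and
\[
\int_{M_t}\kappa_I(a)=\sum_{\mu_p<t}\frac{a_p(1)}{e_p}\qquad\text{for } a\in A^d.
\]
\item The centred Poincar\'e polynomial $P_I=\sum_k b_{2k}(M_t)\zeta^{2k-d}$ equals $\sum_{\mu_p<t}[\nu_p]$.
\end{enumerate}
\end{proposition}

\begin{definition}
Let $(Y,\omega)$ be a compact symplectic orbifold of dimension $2d$ without odd cohomology. It satisfies the \textbf{hard Lefschetz theorem} if $[\omega]^{d-2k}\colon H^{2k}(Y)\to H^{2d-2k}(Y)$ is bijective for all $k\leq d/2$. It satisfies the \textbf{Hodge--Riemann relations} if $(-1)^k\int_Ya^2[\omega]^{d-2k}>0$ for all such $k$ and all non-zero real $a\in H^{2k}(Y)$ with $a[\omega]^{d-2k+1}=0$.
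\end{definition}

\section{The quantum $\cD$-module}\label{sec:quantum}

Until Theorem \ref{thm:main}, we assume that the action is positive and that $[\omega]$ is a multiple of a rational class. After rescaling $\omega$ and translating $\mu$, the class $[\omega]$ and the numbers $\mu_p$ are integral.

Let $\cD$ be the ring of algebraic differential operators on the torus with coordinates $(q,s)$. It is generated by $q^{\pm1}$, $s^{\pm1}$ and the vector fields $\nabla=q\partial_q$ and $x=s\partial_s$. Put $G_p(x)=\prod_l\Gamma(1+w_{p,l}x)$. We let $\cD$ act on $\cV=\bigoplus_{p\in F}\bC(x)((q))$, with $q$ and $x$ acting by multiplication and
\begin{equation}\label{eq:action}
(\nabla f)_p=(q\partial_q-\mu_px)f_p,\qquad (s^rf)_p(x)=q^{r\mu_p}\frac{G_p(x)}{G_p(x-r)}\,f_p(x-r)\quad (r\in\bZ).
\end{equation}
The relations of $\cD$ are checked directly. The quotient in \eqref{eq:action} is a rational function. Since $1/\Gamma$ has simple zeros exactly at $0,-1,-2,\ldots$, its order at $x=0$ is
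\begin{equation}\label{eq:order}
\operatorname{ord}_0\frac{G_p(x)}{G_p(x-r)}=\begin{cases} n-i_p & \text{if } r>0,\\ i_p&\text{if } r<0.\end{cases}
\end{equation}
Let $\cO$ be the local ring of $\bC[x]$ at $0$, and set $A_\cO=A\otimes_{\bC[x]}\cO$ and $\cM=A[q,q^{-1}]$.

\begin{proposition}\label{prop:quantum}
There is an injective $\bC[x,q^{\pm1}]$-linear map $\Phi\colon\cM\to\cV$ such that
\begin{enumerate}
\item $\Phi=\mathrm{Id}+\sum_{j>0}q^j\Phi_j$ with $\Phi_j\in\operatorname{End}_\cO(A_\cO)$;
\item $\Phi(\cM)$ is a $\cD$-submodule of $\cV$.
\end{enumerate}
The resulting $\cD$-module $\cM$ is holonomic.
\end{proposition}

\begin{proof}
We use genus zero equivariant Gromov--Witten invariants with descendants. For Hamiltonian torus actions on compact symplectic manifolds, these invariants, the Kontsevich--Manin axioms and the virtual localization formula are established in \cite{HS,Hirschi}. By localization, only sums of classes of invariant spheres contribute.

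The quantum product is defined by $(\tw*a,b)=\sum_\beta\langle\tw,a,b\rangle_\beta\, q^{\omega(\beta)}$. For homogeneous $a$ and $b$, the invariant is a polynomial in $x$ of degree $1+\deg a+\deg b-n-c_1(\beta)$. Hence, by \eqref{eq:bound}, the operator $\tw*=\tw+\sum_{j>0}q^j\Omega_j$ is polynomial in $q$. The fundamental solution $\Phi^z$ of the quantum connection is given by
\[
(\Phi^za,b)=(a,b)+\sum_{\beta\neq0}\Big\langle a,\frac{b}{z-\psi}\Big\rangle_\beta q^{\omega(\beta)}.
\]
By localization, its coefficients are rational functions of $(x,z)$ with homogeneous denominators. It satisfies the usual identities
\begin{equation}\label{eq:fundamental}
\Phi^z\circ(zq\partial_q+\tw*)=(zq\partial_q+\tw)\circ\Phi^z,\qquad (\Phi^{-z}b,\Phi^za)=(b,a).
\end{equation}
Let $\Phi=\Phi^1$. The first identity shows that $\nabla$ preserves $\Phi(\cM)$. It also gives the recursion $(j+\operatorname{ad}\tw)\Phi_j=\sum_{l\geq1}\Phi_{j-l}\Omega_l$. As $\tw$ is nilpotent modulo $x$, the operator $j+\operatorname{ad}\tw$ is invertible on $\operatorname{End}_\cO(A_\cO)$ for $j>0$. This proves 1., and with it the injectivity of $\Phi$.

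Invariance under $s$ is the intertwining property of the shift operator \cite[Theorem 3.14]{Ir1}. That reference deals with algebraic varieties, so we recall the localization argument. Let $E=M\times_{S^1}S^3\to\bC P^1$ be the Seidel fibration, with the almost complex structure induced by $J$. It carries a Hamiltonian action of a two-torus, with equivariant parameters $x$ and $z$. The base has weight $-z$ at $0$ and weight $z$ at $\infty$. The vertical weights at $p$ are $w_{p,l}x$ in the fibre over $0$, and $w_{p,l}(x-z)$ in the fibre over $\infty$. Each $p\in F$ defines a section $\sigma_p$ with normal bundle $\bigoplus_l O(-w_{p,l})$, and $[\omega]$ extends to a class $\hat\omega$ on $E$ with $\hat\omega(\sigma_p)=\mu_p$. Consider the sum over section classes
\[
Z(b,a)=\sum_\sigma\langle\iota_{0*}b,\iota_{\infty*}a\rangle^E_\sigma\,q^{\hat\omega(\sigma)},
\]
where $\iota_0$ and $\iota_\infty$ are the inclusions of the two fibres.

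A torus-fixed stable map which contributes to $Z$ consists of a section $\sigma_p$ and of fixed stable maps in the two fibres, possibly absent, attached to it at $p$. The deformations and obstructions of $\sigma_p$ contribute
\[
\prod_{w_{p,l}>0}\ \prod_{c=1}^{w_{p,l}-1}(w_{p,l}x-cz)\prod_{w_{p,l}<0}\ \prod_{c=0}^{-w_{p,l}}(w_{p,l}x+cz)^{-1},
\]
which for $z=1$ equals $G_p(x)/(G_p(x-1)\,e_px^n)$. Moving the two fibres contributes the inverses of their normal weights, and these cancel against the push-forwards $\iota_{0*}$ and $\iota_{\infty*}$. Smoothing the nodes contributes $1/(-z-\psi)$ over $0$ and $1/(z-\psi)$ over $\infty$. The sums over the classes in the two fibres are therefore $(\Phi^{-z}b)_p(x)$ and $(\Phi^za)_p(x-z)$. Altogether,
\begin{equation}\label{eq:shift}
Z(b,a)|_{z=1}=\big((\Phi^{-z}b)|_{z=1},\,s\,\Phi a\big).
\end{equation}

On the other hand, $\langle\iota_{0*}b,\iota_{\infty*}a\rangle^E_\sigma$ is a polynomial in $(x,z)$. For $\sigma=\sigma_p+\beta$ its degree is $\deg a+\deg b-n+\sum_lw_{p,l}-c_1(\beta)$. By \eqref{eq:bound}, only finitely many powers of $q$ occur in $Z(b,a)$. Since the pairing on $A$ is perfect, $Z(\,\cdot\,,a)|_{z=1}=(\,\cdot\,,a')$ for some $a'\in\cM$. Now \eqref{eq:fundamental} and \eqref{eq:shift} give $s\Phi a=\Phi a'$. The same argument for the inverse circle action shows that $s^{-1}$ preserves $\Phi(\cM)$, which proves 2.

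Finally, filter the free $\bC[x,q^{\pm1}]$-module $\cM$ by the degree in $x$, $q$ and $q^{-1}$. Each generator of $\cD$ raises the filtration by a bounded amount, and the dimensions grow quadratically. Hence $\cM$ is holonomic.
\end{proof}

\section{Nearby cycles on a two-dimensional torus}\label{sec:nearby}

In this section $\cN$ is an arbitrary holonomic $\cD$-module. A \textbf{lattice} in $\cN$ is a finitely generated $\bC[\nabla,x]$-submodule $\Lambda$ whose translates $q^js^r\Lambda$ span $\cN$. Any lattice lies in a finite sum of translates of any other, so nothing below depends on the choice of $\Lambda$. For $t\in\bR$ we put
\[
\theta_t=\nabla+tx.
\]

\subsection{Unipotent functionals}

Let $t=a/b$ be rational, in lowest terms with $b>0$, and give $q^js^r$ the weight $j+tr$. Put $u=s^bq^{-a}$, and choose a monomial $v$ of weight $1/b$. Then $(u,v)$ are coordinates on the torus, and $v\partial_v=b\theta_t$. The subspaces
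\[
U_t^K=\sum_{j+tr\geq K}q^js^r\Lambda
\]
form a good $V$-filtration along $v=0$.

We recall the standard description of nearby cycles (see \cite{Kashiwara}). By the existence of Bernstein polynomials, $\theta_t$ acts locally finitely on $\cN/U_t^K$, and its generalized kernel $\Psi_t\cN$ is independent of $K\gg0$. This is the module of \textbf{unipotent nearby cycles} along $v=0$. It is a holonomic module on the $u$-torus, with a nilpotent endomorphism $\theta_t$. We let $u\partial_u$ act on it as $x/b$. This differs from the usual action by a multiple of $\theta_t$, which makes no difference on the graded pieces used below.

In the same way, a holonomic module $P$ on the $u$-torus, with lattice $\Lambda_P$, has finite-dimensional spaces of unipotent nearby cycles $P^+$ at $u=0$ and $P^-$ at $u=\infty$. They are the generalized kernels of $x$ on $P/\sum_{r\geq K}u^{\pm r}\Lambda_P$ for $K\gg0$. We write $\Psi_t^\pm\cN=(\Psi_t\cN)^\pm$. All these functors are exact. Projection onto the generalized kernels gives natural $\bC[\nabla,x]$-linear surjections
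\[
\pi_t^\pm\colon\cN\longrightarrow\Psi_t^\pm\cN.
\]

\begin{definition}
A linear form $\ell$ on $\cN$ is \textbf{unipotent} if it vanishes on $(\nabla,x)^m\cN$ for some $m$. Its \textbf{support} is the set of $(j,r)\in\bZ^2$ with $\ell(q^js^r\Lambda)\neq0$. We denote by $\Sol_t(\cN)$ the space of unipotent forms on whose support $j+tr$ is bounded above.
\end{definition}

\begin{lemma}\label{lem:functionals}
Let $t<t'$ be rational.
\begin{enumerate}
\item A linear form factors through $\pi_t^\pm$ if and only if it lies in $\Sol_t(\cN)$ and $\pm r$ is bounded above on the intersection of its support with each line $j+tr=\mathrm{const}$. In particular, every form in $\Sol_t(\cN)\cap\Sol_{t'}(\cN)$ factors through $\pi_t^+$ and through $\pi_{t'}^-$.
\item Suppose that the rays through $(1,t)$ and $(1,t')$ span a cone in the fan of a smooth toric surface. Let $v_1,v_2$ be the monomial coordinates at the corresponding fixed point. Then
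\[
\Sol_t(\cN)\cap\Sol_{t'}(\cN)\cong\operatorname{Hom}_\cD(\cN,R),\qquad R=\bC[[v_1,v_2]][(v_1v_2)^{-1},\log v_1,\log v_2].
\]
The transposes of $\theta_t$ and $\theta_{t'}$ correspond to positive multiples of the operators $N_i=\partial/\partial\log v_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A unipotent form vanishes on the generalized eigenspaces of $\theta_t$ and of $x$ with non-zero eigenvalue. It therefore factors through $\Psi_t\cN$ exactly when it vanishes on some $U_t^K$. It then factors through $\Psi_t^\pm\cN$ exactly when it vanishes on $u^{\pm r}\Lambda'$ for $r\gg0$, for each finite sum $\Lambda'$ of translates of $\Lambda$. This is 1.

Given a homomorphism $\varphi\colon\cN\to R$, let $\ell(m)$ be the constant term of $\varphi(m)$. The poles and the powers of the logarithms in $\varphi(\Lambda)$ are bounded. Moreover, the exponents of $v_1$ and $v_2$ in $q^js^r$ are positive multiples of $j+tr$ and $j+t'r$. Hence $\ell\in\Sol_t(\cN)\cap\Sol_{t'}(\cN)$. The inverse construction is
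\[
\varphi(m)=\sum_{\alpha\in\bZ^2}v^{-\alpha}\sum_{k_1,k_2\geq0}\frac{(\log v_1)^{k_1}(\log v_2)^{k_2}}{k_1!\,k_2!}\,\ell\big((v_1\partial_{v_1})^{k_1}(v_2\partial_{v_2})^{k_2}v^\alpha m\big),
\]
and this formula also gives the last assertion.
\end{proof}

\subsection{Semisimple modules}

A nilpotent endomorphism $N$ of an object of an abelian category has a \textbf{monodromy filtration} $W=W(N)$. It is characterized by $NW_l\subset W_{l-2}$ and $N^l\colon\gr_l^W\cong\gr_{-l}^W$ for $l\geq0$, so it is preserved by exact functors. If $N$ acts on a vector space $V$ with Jordan blocks of sizes $m_i$, we put
\[
\chi(N;V)=\sum_l\zeta^l\dim\gr_l^WV=\sum_i[m_i].
\]
This polynomial determines the $m_i$.

\begin{theorem}[Mochizuki]\label{thm:mochizuki}
\begin{enumerate}
\item Let $v$ be a regular function on a smooth complex algebraic variety. For a semisimple holonomic module on $\{v\neq0\}$, the graded pieces of the monodromy filtration on the unipotent nearby cycles along $v=0$ are semisimple.
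\item Consider a semisimple algebraic flat bundle on a Zariski open subset of a smooth projective surface. After finitely many point blow-ups, its polar divisor has normal crossings and it has good formal structure. This persists if crossing points are blown up further. At a crossing $v_1v_2=0$, the operators $N_1,N_2$ on the space of solutions with values in $R$ then have the following properties. The filtration $W(a_1N_1+a_2N_2)$ is the same for all real $a_1,a_2>0$. On $\gr_l^{W(N_1)}$ it induces the monodromy filtration of $N_2$, centred at $l$, and likewise with the indices exchanged.
\end{enumerate}
\end{theorem}

The first statement is the part of Kashiwara's conjecture which concerns nearby cycles \cite{Mo2}. For the blow-ups in the second, see \cite{Kedlaya,Mo2}. A semisimple flat bundle underlies a wild harmonic bundle, whose regular formal part at a crossing underlies a tame harmonic bundle \cite{Mo2}. The residues of the latter form a polarized mixed twistor structure and have the stated properties \cite{Mo1}. For variations of Hodge structure these properties are due to Cattani and Kaplan \cite{CaKa}.

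\begin{corollary}\label{cor:subdivision}
Let $\cN$ be semisimple. Every finite subset of $\bQ$ can be enlarged to a finite subset with the following property. For consecutive elements $t<t'$, let $V$ be the dual of $\Sol_t(\cN)\cap\Sol_{t'}(\cN)$. Then, for every real $\tau\in(t,t')$,
\[
\chi(\theta_\tau;V)=\sum_l\zeta^l\chi\big(x;\gr_l^{W(\theta_t)}V\big)=\sum_l\zeta^l\chi\big(x;\gr_l^{W(\theta_{t'})}V\big).
\]
\end{corollary}

\begin{proof}
The module $\cN$ is a semisimple flat bundle on a Zariski open subset of the torus. Take a smooth projective toric surface whose fan contains the rays through $(1,t)$ for the given numbers $t$, and blow it up as in Theorem \ref{thm:mochizuki}. Blowing up a torus-fixed point subdivides the fan, and the other blow-ups change nothing near the fixed points. We add the slopes of all rays of the final fan which lie between the given ones. Now apply Lemma \ref{lem:functionals} and Theorem \ref{thm:mochizuki}. The operator $\theta_\tau$ is a positive combination of $\theta_t$ and $\theta_{t'}$, and each of these two acts as a non-zero multiple of $x$ on the graded pieces defined by the other.
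\end{proof}

\section{Nearby cycles and reduced spaces}\label{sec:reduced}

We return to $\cM$, with the lattice $\Lambda=\bC[\nabla,x]A\subset A[q]$. For $m\in\cM$, let $\Phi(m)_0\in A_\cO$ be the coefficient of $q^0$ in $\Phi(m)$. As $x$ is nilpotent on $H_I$, the Kirwan map extends to $A_\cO$. We define
\[
k_I\colon\cM\longrightarrow H_I,\qquad k_I(m)=\kappa_I(\Phi(m)_0).
\]
This map is onto, since it equals $\kappa_I$ on $A$. By \eqref{eq:action}, it transforms $\theta_t$ into multiplication by $\kappa_I(\tw+tx)$, which we also denote by $\theta_t$.

\begin{proposition}\label{prop:kirwan}
Let $I$ be a chamber and $t\in\bar I$ a rational number.
\begin{enumerate}
\item $k_I(q^js^r\Lambda)=0$ whenever $j+tr>0$.
\item If $t\pm\varepsilon\in I$ for small $\varepsilon>0$, then $\pi_t^\pm$ and $k_I$ have the same kernel. Thus $\Psi_t^\pm\cM=H_I$.
\end{enumerate}
\end{proposition}

\begin{proof}
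Let $m\in q^js^r\Lambda$ with $j+tr>0$. The $p$-component of $\Phi(m)$ is divisible by $q^{j+r\mu_p}$. So $\Phi(m)_0$ vanishes at $p$ unless $r(\mu_p-t)<0$. It is therefore supported on one side of $I$, and 1.\ follows from Proposition \ref{prop:classical}.

We prove 2.\ for the upper sign; the other case is symmetric. By 1.\ and Lemma \ref{lem:functionals}, the map $k_I$ factors through $\pi_t^+$. Conversely, let $\ell$ be a linear form which factors through $\pi_t^+$. For large $K$ it vanishes on $q^KA[q]$, on $x^K\cM$ and on $\nabla^K\cM$. By Proposition \ref{prop:quantum}, $\Phi$ induces an isomorphism
\[
\cM/(q^KA[q]+x^K\cM)\cong\bigoplus_{j<K}q^jA_\cO/x^KA_\cO.
\]
On the $j$-th summand $\nabla$ acts as $j+\tw$, which is invertible for $j\neq0$. Hence $\ell(m)=\ell_0(\Phi(m)_0)$ for a linear form $\ell_0$ on $A_\cO/x^KA_\cO$. We have to show that $\ell_0$ vanishes on the kernel of $\kappa_I$.

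Let $\delta_p\in A$ be the equivariant Poincar\'e dual of $p$. It restricts to $e_px^n$ at $p$ and to zero at the other fixed points. For $r\neq0$, put $j=-r\mu_p$ and
\[
g_{p,r}=\Phi(q^js^r\delta_p)_0\in A_\cO.
\]
By \eqref{eq:action}, this class vanishes at every $p'\neq p$ with $r(\mu_{p'}-\mu_p)\geq0$. At $p$ it equals $e_p(x-r)^nG_p(x)/G_p(x-r)$.

If $\mu_p>t$, let $r\to-\infty$; then $j+tr\to+\infty$. If $\mu_p\leq t$, let $r\to+\infty$; then either $j+tr\to+\infty$, or $j+tr=0$ throughout. In all cases Lemma \ref{lem:functionals} shows that $\ell$ vanishes on $q^js^r\Lambda$ for large $|r|$. This subspace is stable under $x$, so $\ell_0$ vanishes on $\cO g_{p,r}$. We fix such an $r$ for each $p$.

For $\mu_p>t$, the class $g_{p,r}$ vanishes at all other fixed points with $\mu\leq\mu_p$. By \eqref{eq:order}, its value at $p$ is a unit times $x^{i_p}$. By item 2 of Proposition \ref{prop:classical} and induction on the level, these classes generate the module of all elements of $A_\cO$ supported above $I$. In the same way, the $g_{p,r}$ with $\mu_p\leq t$ generate the elements supported below $I$. Together they generate the kernel of $\kappa_I$.
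\end{proof}

Choose a composition series $(\cM_i)$ of $\cM$, and let $\cN=\bigoplus_i\cM_i/\cM_{i-1}$. This module is semisimple. For each chamber we put
\[
V_I=\bigoplus_ik_I(\cM_i)/k_I(\cM_{i-1}).
\]

\begin{corollary}\label{cor:graded}
Let $t<t'$ be rational numbers in $\bar I$. As $\bC[\nabla,x]$-modules,
\[
\Psi_t^+\cN=\Psi_{t'}^-\cN=(\Sol_t(\cN)\cap\Sol_{t'}(\cN))^*=V_I.
\]
\end{corollary}

\begin{proof}
By exactness, $\Psi_t^+\cM_i$ is the image of $\cM_i$ in $\Psi_t^+\cM=H_I$, that is, $k_I(\cM_i)$. So $\Psi_t^+\cN=V_I$, and likewise $\Psi_{t'}^-\cN=V_I$. A lattice of $\cM_i$ lies in a finite sum of translates of $\Lambda$. Hence item 1 of Proposition \ref{prop:kirwan} shows that every linear form on $V_I$ lies in $\Sol_t(\cN)\cap\Sol_{t'}(\cN)$. The opposite inclusion is part of Lemma \ref{lem:functionals}.
\end{proof}

To compare the two sides of a level $t$, we need the simple constituents of $\Psi_t\cN$.

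\begin{proposition}\label{prop:wall}
Let $t$ be rational, and let $W=W(\theta_t)$ on $\Psi_t\cN$. Then $\gr^W\Psi_t\cN$ is a direct sum of modules $u^\alpha\bC[u^{\pm1}]$, with $\alpha\in\bC$, and of one simple module $P_p$ for each fixed point with $\mu_p=t$. The $P_p$ lie in $\gr_0^W$, and $x$ acts on $P_p^\pm$ as a single Jordan block of size $(\pm\nu_p)_+$.
\end{proposition}

\begin{proof}
The module $\gr^W\Psi_t\cN$ is semisimple by Theorem \ref{thm:mochizuki}. A simple summand with $\bC[x]$-torsion contains an eigenvector of $x$, so it is of the form $u^\alpha\bC[u^{\pm1}]$. To find the other summands we apply the exact functor $\bC(x)\otimes_{\bC[x]}(\,\cdot\,)$.

The module $\Psi_t\cM$ is a quotient of $\cM/q^KA[q]$ on which $\theta_t$ is nilpotent. Over $\bC(x)$, the map $\Phi$ identifies $\cM/q^KA[q]$ with $\bigoplus_{j<K}\bigoplus_p\bC(x)q^j$. There $\theta_t$ is diagonal, with entries $j+(t-\mu_p)x$. So only the summands with $j=0$ and $\mu_p=t$ can survive in $\Psi_t\cM$. They do survive, since the projection onto them vanishes on $\theta_t\cM$ and on $U_t^K$ for $K>0$. If such points $p$ exist, then $t$ is an integer and $u=sq^{-t}$. Therefore
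\begin{equation}\label{eq:generic}
\bC(x)\otimes\Psi_t\cM=\bigoplus_{\mu_p=t}\bC(x),\qquad \theta_t=0,\qquad (u^rf)_p=\frac{G_p(x)}{G_p(x-r)}f_p(x-r).
\end{equation}
It follows that $\theta_t$ also vanishes on $\bC(x)\otimes\Psi_t\cN$, so the torsion-free summands lie in $\gr_0^W$. They remain simple over $\bC(x)$. By the Jordan--H\"older theorem there is exactly one of them, $P_p\subset\bC(x)$, for each summand of \eqref{eq:generic}.

The $P_p$ are hypergeometric modules (compare \cite{LS}), and we compute $P_p^\pm$ directly. Let $0\neq f\in P_p$. By \eqref{eq:order}, the order of $u^rf$ at $x=0$ is $n-i_p$ for $r\gg0$, and $i_p$ for $r\ll0$. Put $o=\min(i_p,n-i_p)$. The elements $f$ with $\operatorname{ord}_0u^rf\geq o$ for all $r$ form a submodule. It is non-zero, because we can multiply any $f$ by a polynomial which vanishes to high order at finitely many integers. So it is all of $P_p$, and $\cO\otimes P_p=x^o\cO$. Using the lattice $\bC[x]f$, we obtain
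\[
P_p^+=x^o\cO/x^{n-i_p}\cO,\qquad P_p^-=x^o\cO/x^{i_p}\cO.\qedhere
\]
\end{proof}

\section{The Lefschetz property}\label{sec:lefschetz}

\subsection{Jordan blocks of the reduced symplectic class}

For $t\in\bR$, let $I^\pm$ be the chamber which contains $t\pm\varepsilon$ for small $\varepsilon>0$.

\begin{proposition}\label{prop:jordan}
For every chamber $I$ and every real $t\in I$ we have $\chi(\theta_t;V_I)=P_I$. If $t$ is a critical value, there are positive integers $m_i$ with
\[
\sum_i[m_i]=P_{I^+}-\sum_{\mu_p=t}[(\nu_p)_+],
\]
such that the Jordan blocks of $\theta_t$ on $V_{I^+}$ have the sizes $m_i$, apart from further blocks of size one.
\end{proposition}

\begin{proof}
For unbounded $I$ we have $V_I=0$ and $P_I=0$. Apply Corollary \ref{cor:subdivision} to $\cN$, starting from the critical values and one number on either side of $\mu(M)$. Consecutive elements of the resulting set lie in the closure of one chamber $I$, and the space $V$ attached to them is $V_I$ by Corollary \ref{cor:graded}. In particular, $\chi(\theta_\tau;V_I)$ is constant between consecutive elements.

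Let $t$ be an element other than the first and the last. Denote by $\chi^\pm$ the constant values on its two sides. Let $c_l$ be the multiplicity of the trivial module $\bC[u^{\pm1}]$ in $\gr_l^W\Psi_t\cN$. The maps induced by $\theta_t$ on the graded pieces preserve isotypic components. Hence $\sum_lc_l\zeta^l=\sum_i[m_i]$ for some positive integers $m_i$.

By exactness,
\[
\gr_l^{W(\theta_t)}V_{I^\pm}=(\gr_l^W\Psi_t\cN)^\pm.
\]
For $P=u^\alpha\bC[u^{\pm1}]$, the spaces $P^\pm$ vanish if $\alpha\notin\bZ$. If $\alpha\in\bZ$, they are lines on which $x=0$. So Proposition \ref{prop:wall} and Corollary \ref{cor:subdivision} give
\[
\chi^\pm=\sum_i[m_i]+\sum_{\mu_p=t}[(\pm\nu_p)_+],\qquad \chi(\theta_t;V_{I^+})=\sum_i[m_i]+\sum_{\mu_p=t}(\nu_p)_+.
\]
If $t$ is regular, these three polynomials agree. Thus $\chi(\theta_\tau;V_I)$ is constant on each chamber. If $t$ is critical, then $\chi^+-\chi^-=\sum_{\mu_p=t}[\nu_p]$, which is the jump of $P_I$ by Proposition \ref{prop:classical}. Both functions vanish below the minimum of $\mu$, so they are equal. The second assertion now follows from the two displayed formulas.
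\end{proof}

\begin{lemma}\label{lem:rank}
Let $L$ be an operator of degree one on a graded vector space $H=\bigoplus_{k=0}^dH^k$. Suppose that $\sum_k\zeta^{2k-d}\dim H^k=\sum_i[m_i]$ with $m_i>0$, and that $\rk L^m\geq\sum_i(m_i-m)_+$ for all $m\geq1$. Then $L^{d-2k}\colon H^k\to H^{d-k}$ is bijective for $k\leq d/2$.
\end{lemma}

\begin{proof}
The ranges of degrees occupied by the $[m_i]$ are nested. Hence
\[
\sum_i(m_i-m)_+=\sum_k\min(\dim H^k,\dim H^{k+m}).
\]
So every map $L^m\colon H^k\to H^{k+m}$ has maximal rank.
\end{proof}

\begin{corollary}\label{cor:HL}
For every regular value $t$, the reduced space $(M_t,\omega_t)$ satisfies the hard Lefschetz theorem. If $t$ is critical and $k<d/2$, then the rank of $\theta_t^{d-2k}$ on $H_{I^+}^{2k}$ is
\[
\dim H_{I^+}^{2k}-\#\{p\mid\mu_p=t,\ i_p\leq k\}.
\]
\end{corollary}

\begin{proof}
The space $V_I$ is the graded space of a $\theta_t$-invariant filtration of $H_I$. So the rank of $\theta_t^m$ on $H_I$ is at least its rank on $V_I$. The first statement follows from Proposition \ref{prop:jordan} and Lemma \ref{lem:rank}.

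Let $t$ be critical, and let $Y\subset H_{I^+}$ be spanned by the images of the classes $x^l\tau_p^+$ with $\mu_p=t$ and $0\leq l<\nu_p$. By Proposition \ref{prop:classical}, the Poincar\'e pairing of $x^l\tau_p^+$ with a class $b$ of complementary degree is $b_p(1)/e_p$. Hence these classes are independent, the pairing is non-degenerate on $Y$, and $\theta_tY=0$. The complement $Y^\perp$ is $\theta_t$-invariant, and its centred Poincar\'e polynomial is $P_{I^+}-\sum_{\mu_p=t}[(\nu_p)_+]$. By Proposition \ref{prop:jordan}, Lemma \ref{lem:rank} applies to $Y^\perp$. This gives the stated rank.
\end{proof}

\subsection{The Hodge--Riemann relations}

\begin{proposition}\label{prop:HR}
For every regular value $t$, the reduced space $(M_t,\omega_t)$ satisfies the Hodge--Riemann relations.
\end{proposition}

\begin{proof}
We use real coefficients. Fix $k\leq d/2$, put $m=d-2k$, and consider on $A^k$ the form
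\[
Q_t(a,b)=\sum_{\mu_p<t}\frac{a_p(1)b_p(1)(t-\mu_p)^m}{e_p}.
\]
The same sum taken over all of $F$ is zero, because $d<n$. For regular $t$, the form $Q_t$ is the pullback of $\int_{M_t}ab[\omega_t]^m$. By the Lefschetz decomposition, it suffices to prove for each $k$ that
\begin{equation}\label{eq:signature}
\operatorname{sign}Q_t=\sum_{j\leq k}(-1)^j\big(b_{2j}(M_t)-b_{2j-2}(M_t)\big).
\end{equation}
Both sides vanish for $t\ll0$. They are constant on chambers, since $Q_t$ has constant rank there by Corollary \ref{cor:HL}.

Let $c$ be a critical value, and put
\[
F^+=\{p\mid\mu_p=c,\ i_p\leq k\},\qquad F^-=\{p\mid\mu_p=c,\ n-i_p\leq k\}.
\]
These sets are disjoint. By Proposition \ref{prop:classical}, $b_{2k}(M_t)$ jumps at $c$ by $|F^+|-|F^-|$, and the right-hand side of \eqref{eq:signature} jumps by
\begin{equation}\label{eq:jump}
\sum_{p\in F^+}(-1)^{i_p}-\sum_{p\in F^-}(-1)^{n-i_p}.
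\end{equation}
For $p\in F^\pm$, let $a^p\in A^k$ be the product of $\tau_p^\pm$ with a power of $x$. Let $B\subset A^k$ consist of the classes which vanish on $F^+\cup F^-$. For $t\neq c$ near $c$ and $p\in F^\pm$,
\[
Q_t(a^p,b)=\begin{cases}\pm b_p(1)(t-c)^m/e_p&\text{if }\pm(t-c)>0,\\ 0&\text{otherwise.}\end{cases}
\]
So the decomposition $A^k=B\oplus\bigoplus_p\bR a^p$ is $Q_t$-orthogonal. Since $e_p$ has sign $(-1)^{i_p}$ and $m\equiv n-1$ modulo $2$, the lines $\bR a^p$ contribute exactly \eqref{eq:jump} to the jump of the signature.

It remains to see that the signature of $Q_t|_B$ does not jump. If $m=0$, every fixed point at level $c$ lies in $F^+\cup F^-$, so $Q_t|_B$ is constant near $c$. If $m>0$, then $Q_t|_B$ is continuous in $t$. By both parts of Corollary \ref{cor:HL}, its rank is $b_{2k}(M_{c+\varepsilon})-|F^+|$ for all $t$ near $c$, including $t=c$. Hence its signature is constant.
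\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a compact connected symplectic manifold with a Hamiltonian circle action with isolated fixed points. Assume that $M$ is monotone or, more generally, that the action is positive and $[\omega]$ is a multiple of a rational class. Then $(M,\omega)$ and all its regular reduced spaces satisfy the hard Lefschetz theorem and the Hodge--Riemann relations.
\end{theorem}

\begin{proof}
For the reduced spaces, this is Corollary \ref{cor:HL} and Proposition \ref{prop:HR}. To treat $M$, let the circle rotate a sphere $S^2$ of integral area $C>\max\mu-\min\mu$, with speed one and momentum image $[0,C]$. The diagonal action on $M\times S^2$ has isolated fixed points. It is positive, because an invariant holomorphic sphere projects in each factor to a point or to an invariant sphere. For $\max\mu<t<C+\min\mu$, every orbit at level $t$ meets the product of $M$ with a fixed meridian exactly once. Hence the reduced space of $M\times S^2$ at $t$ is $(M,\omega)$.
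\end{proof}

\begin{corollary}\label{cor:unimodal}
If a compact connected symplectic manifold of dimension $2n$ carries a positive Hamiltonian circle action with isolated fixed points, then
\[
b_0\leq b_2\leq\cdots\leq b_{2\lfloor n/2\rfloor}.
\]
In particular, this holds for every compact monotone symplectic manifold with a Hamiltonian torus action with isolated fixed points.
\end{corollary}

\begin{proof}
A nearby invariant symplectic form with rational class tames the same $J$, and the action remains Hamiltonian because $b_1=0$. For the second statement, restrict to a generic circle.
\end{proof}

Thus the unimodality hypothesis in the boundedness results of \cite{KSZ} is always satisfied.

\begin{remark}\label{rem:limit}
Positivity enters only through \eqref{eq:bound}, which makes $\nabla$ and $s^{\pm1}$ polynomial in $q$. For an arbitrary action these operators are formal series, and Theorem \ref{thm:mochizuki} does not apply. Our argument gives no information in that case.
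\end{remark}

\section{Closed Reeb orbits and the Lefschetz map}\label{sec:reeb}

\subsection{Monotone K-cosymplectic manifolds}

Let $(X,\eta,\omega)$ be a compact connected K-cosymplectic manifold of dimension $2n+1\geq3$. Thus $\eta$ and $\omega$ are closed, $\eta\wedge\omega^n$ is a volume form, and the Reeb field $\xi$ is Killing for some metric. We call $X$ \textbf{monotone} if the first Chern class of the symplectic bundle $\ker\eta$ is a positive multiple of $[\omega]$. The \textbf{Lefschetz map} $\cL\colon H^k(X;\bR)\to H^{2n+1-k}(X;\bR)$, for $k\leq n$, is defined on $\xi$-invariant forms by
\[
\cL(\alpha)=\omega^{n-k}\wedge(\omega\wedge\imath_\xi\alpha+\eta\wedge\alpha);
\]
see \cite[Section 4.2]{BG}.

\begin{theorem}
Suppose that $X$ is monotone, has $b_1(X)=1$, and has only finitely many closed Reeb orbits. Then $\cL$ is an isomorphism in every degree, and $b_0(X)\leq b_1(X)\leq\cdots\leq b_n(X)$.
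\end{theorem}

\begin{proof}
Let $T$ be the closure of the Reeb flow in the isometry group. By \cite[Sections 7.1 and 8.1]{BG}, the kernel of $\eta$ in its Lie algebra defines a subtorus $T_0$. The action of $T_0$ is Hamiltonian, and its fixed point set is the union of the closed Reeb orbits.

Since $b_1(X)=1$, the periods of $\eta$ are discrete. So $X$ fibres over the circle, with fibre a compact connected leaf $M$ of $\ker\eta$. This leaf is monotone, and $T_0$ acts on it in a Hamiltonian way with finitely many fixed points. Theorem \ref{thm:main} applies to a generic circle in $T_0$.

Restriction to $M$ identifies the basic forms of the Reeb foliation with the forms invariant under the return map $\varphi$. As $\varphi$ lies in a compact group, the basic cohomology is $H_B=H^*(M;\bR)^\varphi$. It inherits the hard Lefschetz property, because $\varphi$ preserves $[\omega]$. By \cite[Section 4.1]{BG} we have $H^k(X;\bR)=H_B^k\oplus[\eta]H_B^{k-1}$, and in this splitting
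\[
\cL(a+[\eta]b)=[\omega]^{n-k+1}b+[\eta][\omega]^{n-k}a.
\]
Both assertions follow.
\end{proof}

\subsection{An example}

We illustrate the construction for $M=\bC P^1$, with weight $1$ at $\mu=0$ and weight $-1$ at $\mu=1$. The two components of $\Phi(1)$ are
\[
\sum_{j\geq0}\frac{q^j}{j!\,(1\pm x)(2\pm x)\cdots(j\pm x)}.
\]
From \eqref{eq:action} one finds $\nabla\cdot1=(q/s)\cdot1$ and $x\cdot1=(s-q/s)\cdot1$. So $\cM$ is the simple $\cD$-module generated by $e^{s+q/s}$.

For $0<t<1$, both $s$ and $q/s$ have positive weight, and $\Psi_t\cM$ is the trivial module. This corresponds to the cohomology of the reduced space, which is a point. For $t<0$ or $t>1$, the exponent has a pole and $\Psi_t\cM=0$. At the two critical levels we obtain the modules generated by $e^u$ and $e^{1/u}$. These are the modules $P_p$ of Proposition \ref{prop:wall}: the first creates a Jordan block of size one, and the second removes it.

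\begin{thebibliography}{99}\small

\bibitem{BG} G.~Bazzoni, O.~Goertsches, \emph{K-cosymplectic manifolds}, Ann. Global Anal. Geom. 47 (2015).

\bibitem{BMO} A.~Braverman, D.~Maulik, A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem{CaKa} E.~Cattani, A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

\bibitem{CdLM} D.~Chinea, M.~de Le\'on, J.~C.~Marrero, \emph{Topology of cosymplectic manifolds}, J. Math. Pures Appl. 72 (1993).

\bibitem{Cho1} Y.~Cho, \emph{Unimodality of Betti numbers for Hamiltonian circle actions with index-increasing moment maps}, Internat. J. Math. 27 (2016).

\bibitem{Cho2} Y.~Cho, \emph{Unimodality of Betti numbers for Hamiltonian circle actions in dimension ten}, arXiv:2611.38693.

\bibitem{CK1} Y.~Cho, M.~K.~Kim, \emph{Unimodality of the Betti numbers for Hamiltonian circle action with isolated fixed points}, Math. Res. Lett. 21 (2014).

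\bibitem{CK2} Y.~Cho, M.~K.~Kim, \emph{Hamiltonian circle action with self-indexing moment map}, arXiv:1312.6512.

\bibitem{CK3} Y.~Cho, M.~K.~Kim, \emph{Hard Lefschetz property for Hamiltonian torus actions on 6-dimensional GKM manifolds}, J. Symplectic Geom. 16 (2018).

\bibitem{FP} J.~Fine, D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).

\bibitem{GMP} E.~Gonz\'alez, C.~Y.~Mak, D.~Pomerleano, \emph{Affine nil-Hecke algebras and quantum cohomology}, Adv. Math. 415 (2023).

\bibitem{Hirschi} A.~Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.10625.

\bibitem{HS} A.~Hirschi, M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. 30 (2024).

\bibitem{Ir1} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

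\bibitem{Ir2} H.~Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, preprint (2025).

\bibitem{BIRS} L.~Jeffrey, T.~Holm, Y.~Karshon, E.~Lerman, E.~Meinrenken, \emph{Moment maps in various geometries}, BIRS workshop report (2005).

\bibitem{Kalkman} J.~Kalkman, \emph{Cohomology rings of symplectic quotients}, J. Reine Angew. Math. 458 (1995).

\bibitem{Kashiwara} M.~Kashiwara, \emph{Vanishing cycle sheaves and holonomic systems of differential equations}, in Lecture Notes in Math. 1016, Springer (1983).

\bibitem{Kedlaya} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, I: surfaces}, Duke Math. J. 154 (2010).

\bibitem{Kirwan} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press (1984).

\bibitem{KSZ} P.~Konstantis, S.~Sabatini, L.~Zoller, \emph{Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces}, arXiv:2606.28768.

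\bibitem{LS} F.~Loeser, C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).

\bibitem{Luo} S.~Luo, \emph{On graph cohomology and Betti numbers of Hamiltonian GKM manifolds}, arXiv:1206.6111.

\bibitem{McM} P.~McMullen, \emph{On simple polytopes}, Invent. Math. 113 (1993).

\bibitem{Mo1} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).

\bibitem{Mo2} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Teleman} C.~Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul (2014).

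\bibitem{Tolman} S.~Tolman, \emph{Examples of non-K\"ahler Hamiltonian torus actions}, Invent. Math. 131 (1998).

\bibitem{TW1} S.~Tolman, J.~Weitsman, \emph{On semifree symplectic circle actions with isolated fixed points}, Topology 39 (2000).

\bibitem{TW2} S.~Tolman, J.~Weitsman, \emph{The cohomology rings of symplectic quotients}, Comm. Anal. Geom. 11 (2003).

\end{thebibliography}

\end{document}
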